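\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title{A counterexample to a conjecture of Brown, Erd\H{o}s and S\'{o}s}
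\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Write $f^{(3)}(n;s,k)$ for the largest number of triples on $n$ vertices such that no $k$ of them lie within $s$ vertices. The Brown--Erd\H{o}s--S\'{o}s conjecture (1973) states that $f^{(3)}(n;k+3,k)=o(n^2)$ for every $k\ge 3$. The case $k=3$ is the $(6,3)$-theorem of Ruzsa and Szemer\'edi, and all other cases have remained open.

\medskip\noindent
We show that the conjecture is false for $k=5$, by proving that $f^{(3)}(n;8,5)=\Theta(n^2)$.
\end{abstract}

\section{Introduction}

A set of $k$ edges of an $r$-uniform hypergraph (an \emph{$r$-graph}) is an \emph{$(s,k)$-configuration} if its union has at most $s$ vertices. Let $f^{(r)}(n;s,k)$ be the largest size of an $r$-graph on $n$ vertices with no such configuration. Brown, Erd\H{o}s and S\'os \cite{BES1,BES2} proved that $f^{(3)}(n;k+2,k)=\Theta(n^2)$ for all $k\ge2$, and two conjectures grew out of this result. The first is that $n^{-2}f^{(3)}(n;k+2,k)$ converges. This was proved by Delcourt and Postle \cite{DP}, using work of Glock, Joos, Kim, K\"uhn, Lichev and Pikhurko \cite{GJKKLP}; see Letzter and Sgueglia \cite{LS} for other uniformities and exponents. The second, usually called \emph{the} Brown--Erd\H{o}s--S\'os conjecture, is that quadratic growth stops at $k+2$ vertices.

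\begin{conjecture}\label{conj}
For every $k\ge 3$ we have $f^{(3)}(n;k+3,k)=o(n^2)$.
\end{conjecture}

Ruzsa and Szemer\'edi \cite{RS} proved the case $k=3$, which already implies Roth's theorem on arithmetic progressions. No other case has been decided, and the work on the problem falls into three groups.

The first group allows more vertices. S\'ark\"ozy and Selkow \cite{SS} obtained the bound $o(n^2)$ with $k+2+\lfloor\log_2k\rfloor$ vertices in place of $k+3$. Conlon, Gishboliner, Levanzov and Shapira \cite{CGLS} lowered this to $k+O(\log k/\log\log k)$.

The second group restricts the hypergraph. The conjecture holds for subsets of multiplication tables of finite groups; see Solymosi \cite{Sol} for $k=4$ and Nenadov, Sudakov and Tyomkyn \cite{NST} for all $k$. Call a hypergraph \emph{linear} if any two edges share at most one vertex. Santos and Tyomkyn \cite{ST} found $(k+3,k)$-configurations in all large linear $3$-graphs of sufficiently high density, and Gishboliner and Solymosi \cite{GS} lowered the density required.

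The third group concerns lower bounds. The construction in \cite{RS}, which uses Behrend's progression-free sets \cite{Beh}, gives $f^{(3)}(n;k+3,k)\ge n^2e^{-O(\sqrt{\log n})}$ for $k\in\{3,4,5\}$. Bounds of the form $n^{2-o(1)}$ were proved by Ge and Shangguan \cite{GeS} for $k\in\{7,8\}$, and very recently by Kong, Shangguan and Wang \cite{KSW} for $k\in\{6,9,10,11\}$.

Our result is that Conjecture~\ref{conj} fails for $k=5$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every sufficiently large $n$, there is a linear tripartite $3$-graph with $n$ vertices, at least $cn^2$ edges and no $(8,5)$-configuration. In particular, $f^{(3)}(n;8,5)=\Theta(n^2)$.
\end{theorem}

The upper bound is immediate, as no pair of vertices can lie in five edges. We now outline the construction. In a linear tripartite $3$-graph, every $(8,5)$-configuration yields a walk of length five which alternates between the links of two vertices. We call such a walk a \emph{zigzag}. To destroy zigzags, we blow up the vertices and replace each edge by a dense partial Latin square. Each such step costs a constant factor in density, so we can afford only boundedly many. Each step also creates new zigzags inside the inserted squares.

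We first show that all non-constant zigzags in the addition table of a cyclic group of order $2^N$ can be destroyed using squares of order $2^{N^{1-\Omega(1)}}$, and that this can be repeated. After boundedly many rounds, the average number of zigzags per edge is at most $2^{N^{\eps}}$. To remove these, we apply the procedure over a non-linear base hypergraph in which pairs lie in about $K$ edges, where $K$ is much larger than $2^{N^\eps}$. A random set of about a $1/K$ fraction of the vertices then spans a dense, nearly linear $3$-graph with far fewer non-degenerate zigzags than edges.

Several ingredients come from earlier work. We use Behrend's colouring by Euclidean norms \cite{Beh}. The conditions on inner products are related to the constructions of induced matchings by Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky \cite{FLNRRS} and by Alon, Moitra and Sudakov \cite{AMS}. The Hamming balls in Lemma~\ref{lem:colours} are used as in the work of K\v{r}\'{\i}\v{z} \cite{Kriz} and Ruzsa \cite{Ruz}. Latin squares in which each coordinate is twisted by earlier ones also appear in \cite{KSW}. Sampling from a hypergraph with unusually few copies of a configuration was used by Conlon, Lee and Sidorenko \cite{CLS}. The proof is self-contained apart from standard probabilistic estimates and Bertrand's postulate.

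\paragraph{Organisation.}
Section~\ref{sec:prelim} defines zigzags and extensions and states our key tool, Proposition~\ref{prop:clean}. Section~\ref{sec:block} gives two ways of destroying zigzags, from which we deduce the proposition in Section~\ref{sec:clean}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Section~\ref{sec:conclusion} discusses what remains open.

\paragraph{Notation.}
From now on every $3$-graph is tripartite with ordered parts, usually called $X,Y,Z$, and is identified with a subset of $X\times Y\times Z$. A \emph{homomorphism} maps each part to the corresponding part and edges to edges. A \emph{square of order $m$} is a linear $3$-graph whose parts have size $m$. It is \emph{$\delta$-dense} if it has at least $\delta m^2$ edges.

Let $\T=\R/\Z$. We write $\{t\}$ for the fractional part of $t$ and $\|t\|$ for its distance to the nearest integer. For $u\in\T^D$ we put $\|u\|=\max_j\|u_j\|$. The Euclidean norm of a real vector $v$ is $|v|$.

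\section{Preliminaries}\label{sec:prelim}

\subsection{Zigzags}

\begin{definition}
An \emph{$X$-zigzag} in a $3$-graph is a sequence of five edges of the form
\begin{equation}\label{eq:zigzag}
e_1=(x',y',z''),\quad e_2=(x,y',z),\quad e_3=(x',y,z),\quad e_4=(x,y,z'),\quad e_5=(x',y'',z').
\end{equation}
Neither the vertices nor the edges need be distinct. We define $Y$-zigzags and $Z$-zigzags by permuting the roles of the parts cyclically, and a \emph{zigzag} is any of these. The \emph{core} of a zigzag is $(e_2,e_3,e_4)$. A zigzag is \emph{proper} if its core spans six vertices, and \emph{constant} if $e_1=\dots=e_5$.
\end{definition}

We always label an $X$-zigzag as in \eqref{eq:zigzag}. Homomorphisms map zigzags to zigzags. In a linear $3$-graph, an $X$-zigzag is determined by $(x,x',y)$, and it is constant if $x=x'$. In particular, a square of order $m$ has at most $3m^3$ zigzags.

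\begin{lemma}\label{lem:85}
A linear $3$-graph with no proper zigzag has no $(8,5)$-configuration.
\end{lemma}

\begin{proof}
Suppose that five edges span at most eight vertices. They use at most two vertices of some part, say $X$. They use exactly two, since five edges through one vertex span eleven vertices.

Remove these two vertices from the five edges, and colour each resulting pair by the vertex removed from it. By linearity we get a properly $2$-edge-coloured simple graph with five edges and at most six vertices. Its components are paths and even cycles, and at most one is a path. So it is a path with five edges, or it contains a $4$-cycle. In both cases it has a walk $z'',y',z,y,z',y''$ which starts in $Z$, alternates in colour and has four distinct inner vertices. This is a proper $X$-zigzag.
\end{proof}

\subsection{Extensions and towers}

\begin{definition}
Let $\cH$ be a $3$-graph and let $(\cL_e)_{e\in\cH}$ be squares of order $m$, possibly without edges, all on the same three parts. The $3$-graph
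\[
\cH[\cL_e]=\big\{((x,a),(y,b),(z,c)):\ e=(x,y,z)\in\cH,\ (a,b,c)\in\cL_e\big\},
\]
whose parts are the corresponding Cartesian products, is an \emph{extension} of $\cH$ of \emph{degree} $m$ with \emph{fibres} $\cL_e$. A \emph{lift} of a zigzag of $\cH$ is a zigzag of the extension which projects to it. The extension \emph{blocks} the zigzags which have no lift.
\end{definition}

If all fibres equal $\cL$, we write $\cH\times\cL$ for the extension. The following facts are immediate, and we use them freely.
\begin{itemize}
\item If every pair of vertices lies in at most $K$ edges of $\cH$, then the same holds in every extension. In particular, an extension of a square is a square.
\item An extension of $\cH[\cL_e]$ is an extension of $\cH$ whose fibres are extensions of the $\cL_e$, and conversely.
\item The \emph{product} $\cH[\cL_e\times\cL_e']$ of two extensions blocks every zigzag that either of them blocks.
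\end{itemize}

Let $\cC_m=\{(a,b,c)\in\Z_m^3:a+b+c=0\}$. A square of order $m$ is \emph{cyclic} if it is isomorphic to a subgraph of $\cC_m$.

\begin{definition}
A \emph{tower} of empty type is a single edge. For $r\ge1$, a tower of \emph{type} $(m_1,\dots,m_r)$ is an extension of a $10^{-8}$-dense cyclic square of order $m_1$ whose fibres are towers of type $(m_2,\dots,m_r)$. We say that it has $r$ \emph{layers}, of orders $m_1,\dots,m_r$.
\end{definition}

A tower with $r$ layers is a $10^{-8r}$-dense square. The product of two towers is a tower, whose type is the concatenation of their types. Our key tool says that towers have dense extensions with very few zigzags.

\begin{proposition}\label{prop:clean}
For all positive integers $r,A$ there is $\delta>0$ such that, for every large $d$, there is an integer $M$ with $\log M=O_{r,A}(d^{A-1/400})$ and the following property. Every tower with $r$ layers, each of order at most $2^{d^A}$, has an extension of degree $M$ which is a $\delta$-dense square and has at most $2^{\sqrt d}m^2$ zigzags, where $m$ is the order of this square.
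\end{proposition}

\subsection{Functions of low rank}

We store vectors approximately in cyclic groups as follows. Let $m=Q^J$. For $b\in\Z_m$ and $j\in[J]$, put $b^{(j)}=\{Q^{j-1}b/m\}$. The map $b\mapsto b^{(j)}$ is additive modulo $1$. For $f\in\R^J$ put
\[
[f]_Q=\sum_{j=1}^J\lfloor Q\{f_j\}\rfloor\,Q^{J-j}\in\Z_m .
\]
The numbers $[f]_Q^{(j)}$ and $\{f_j\}$ have the same first digit in base $Q$, so
\begin{equation}\label{eq:digits}
\big\|[f]_Q^{(j)}-f_j\big\|\le 1/Q\qquad\text{for all }j\in[J].
\end{equation}

\begin{lemma}\label{lem:rank}
Let $J,P$ be positive integers and let $\cH$ be a $3$-graph. Suppose that $F:X\times\cH\to\R$ has the form $F(x,e)=\sum_{j=1}^Ju_j(x)v_j(e)$, where the $u_j$ and $v_j$ take values in $[-P,P]$. Then $\cH$ has an extension, whose fibres are $10^{-8}$-dense cyclic squares of order $(2\cdot10^8J^2P^2)^J$, which blocks every $X$-zigzag with
\[
\|F(x',e_2)-F(x',e_4)\|\ge10^{-3}.
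\]
\end{lemma}

\begin{proof}
Set $\eps=10^{-4}$, $U=JP/\eps$, $Q=2JUP/\eps$ and $m=Q^J$. Let $n_j(x)$ be an integer nearest to $Uu_j(x)$, so that $|n_j(x)|\le UP$. Define
\[
\lambda_x=\sum_{j}n_j(x)Q^{j-1},\qquad \mu_e=\big[(v_j(e)/U)_{j\in[J]}\big]_Q .
\]
Then $\lambda_x\mu_e/m\equiv\sum_jn_j(x)\mu_e^{(j)}\pmod 1$. By \eqref{eq:digits}, for all $x\in X$ and $e\in\cH$,
\begin{equation}\label{eq:approx}
\|\lambda_x\mu_e/m-F(x,e)\|\le \frac{JUP}{Q}+\frac{JP}{2U}=\eps .
\end{equation}

For $e=(x,y,z)$, let $\cL_e$ consist of the triples $(a,b,c)\in\Z_m^3$ with
\[
a+b+c=\mu_e,\qquad \|\lambda_xb/m\|\le\eps,\qquad\|\lambda_xc/m\|\le\eps .
\]
At least an $\eps$ fraction of any finite subgroup of $\T$ lies within $\eps$ of zero. Hence $\cL_e$ is an $\eps^2$-dense cyclic square.

Consider a lift of an $X$-zigzag, and let $a,a',b,b',c,c'$ be the new coordinates of $x,x',y,y',z,z'$. The edges $e_1,e_3,e_5$ all contain $x'$, so $\|\lambda_{x'}w/m\|\le\eps$ for each $w\in\{b,b',c,c'\}$. The edges $e_2$ and $e_4$ give $\mu_{e_2}-\mu_{e_4}=b'+c-b-c'$. Together with \eqref{eq:approx}, this shows that $\|F(x',e_2)-F(x',e_4)\|\le6\eps<10^{-3}$.
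\end{proof}

\section{Blocking zigzags}\label{sec:block}

\subsection{Zigzags detected by colourings}

The next lemma blocks the zigzags on which two edge-colourings follow a certain pattern. The density of the fibres does not depend on the number of colours.

\begin{lemma}\label{lem:colours}
Let $k$ be large, let $\cH$ be a $3$-graph, and let $S,T:\cH\to\{0,1\}^k$. Then $\cH$ has an extension with $10^{-7}$-dense fibres which blocks every $X$-zigzag such that
\begin{equation}\label{eq:pattern}
S(e_1)=S(e_4),\qquad T(e_2)=T(e_5),\qquad\text{and neither $S$ nor $T$ is constant on the core.}
\end{equation}
The degree of the extension depends only on $k$ and is at most $2^{k^{40}}$.
\end{lemma}

\begin{proof}
Fix a prime $p$ with $4k^2\le p\le8k^2$. For $\sigma\in\{0,1\}^k$ and $i\in\F_p$, let $\sigma[i]=\sum_j\sigma_ji^{j-1}\in\F_p$. If $\sigma\ne\sigma'$, then $\sigma[i]=\sigma'[i]$ for fewer than $k$ values of $i$.

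We use several instances of one construction. Let $\Omega$ be a finite set. Suppose that for each $e\in\cH$ and $i\in\F_p$ we are given a permutation $\pi_{e,i}$ of $\Omega$ and a \emph{mark} $\omega_{e,i}\in\Omega$. Each part of $\cL_e$ is the set of functions $\F_p\times\Omega\to\F_2$. The \emph{readout} of a triple $(a,b,c)$ over $e$ is the vector $\big((a+b)(i,\omega_{e,i})\big)_{i\in\F_p}$. The triple is an edge of $\cL_e$ if its readout has at most $p/2-\sqrt p$ ones and
\[
c(i,\pi_{e,i}(\omega))=(a+b)(i,\omega)+\one[\omega=\omega_{e,i}]\qquad\text{for all }i\in\F_p,\ \omega\in\Omega .
\]
Any two of $a,b,c$ determine the third, so $\cL_e$ is a square of order $2^{p|\Omega|}$. For uniformly random $a,b$ the readout is uniform, so $\cL_e$ is $\frac1{50}$-dense by the central limit theorem. The bound on the number of ones implies that
\begin{equation}\label{eq:agree}
\text{the readouts of any two edges of $\cH[\cL_e]$ agree in at least $2\sqrt p\ge4k$ coordinates.}
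\end{equation}

Consider a lift of an $X$-zigzag, with new coordinates $a,a',b,b',c,c'$ at $x,x',y,y',z,z'$. Fix $i\in\F_p$ and drop it from the notation, so that these become functions on $\Omega$. Let $\pi_j$, $\omega_j$ and $\rho_j$ be the permutation, mark and readout bit of the $j$th edge. Put
\[
t_1=a'+b',\qquad t_2=a+b',\qquad t_3=a'+b,\qquad t_4=a+b .
\]
Then $t_1+t_4=t_2+t_3$, and $\rho_j=t_j(\omega_j)$ for $j\le4$. Moreover, for all $\omega\in\Omega$,
\begin{equation}\label{eq:transport}
\begin{aligned}
c(\pi_j(\omega))&=t_j(\omega)+\one[\omega=\omega_j]\qquad(j=2,3),\\
c'(\pi_4(\omega))&=t_4(\omega)+\one[\omega=\omega_4],\\
c'(\pi_5(\omega_5))&=\rho_5+1 .
\end{aligned}
\end{equation}

\begin{claim}\label{cl:one}
Some instance blocks every $X$-zigzag in which $S(e_1)=S(e_4)$ and exactly one of $S(e_2),S(e_3)$ equals $S(e_4)$.
\end{claim}

\begin{proof}
Take $\Omega=\F_p$, $\omega_{e,i}=S(e)[i]$ and identity permutations. In a lift we have $\omega_1=\omega_4$, so
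\[
\rho_1+\rho_4=(t_2+t_3)(\omega_4)=\one[\omega_2=\omega_4]+\one[\omega_3=\omega_4].
\]
This equals $1$ for all but fewer than $k$ values of $i$, contradicting \eqref{eq:agree}.
\end{proof}

For the other two instances, let $*$ be a new symbol. For $s\in\F_p$, let $\tau_s$ be the transposition of $\F_p\cup\{*\}$ which exchanges $s$ and $*$.

\begin{claim}\label{cl:two}
For every map $I:X\to\{0,1\}^k$, some instance with $|\Omega|=p(p+1)$ blocks every $X$-zigzag in which $S(e_1)=S(e_4)\notin\{S(e_2),S(e_3)\}$ and $I(x)\ne I(x')$.
\end{claim}

\begin{proof}
Take $\Omega=(\F_p\cup\{*\})\times\F_p$. For $e=(x,y,z)$, set
\[
\omega_{e,i}=(S(e)[i],I(x)[i]),\qquad\pi_{e,i}=\tau_{S(e)[i]}\times\mathrm{id}.
\]
Given a lift and $i\in\F_p$, write $s=S(e_1)[i]$ and $v=I(x')[i]$. For all but fewer than $3k$ values of $i$ we have $s\notin\{S(e_2)[i],S(e_3)[i]\}$ and $v\ne I(x)[i]$. Fix such an $i$.

The point $\omega_1=(s,v)$ is fixed by $\pi_2$ and $\pi_3$, and it differs from $\omega_2,\omega_3,\omega_4$. By \eqref{eq:transport}, $t_2(\omega_1)=c(\omega_1)=t_3(\omega_1)$, and hence $t_4(\omega_1)=t_1(\omega_1)=\rho_1$. Since $\pi_4(\omega_1)=(*,v)=\pi_5(\omega_5)$, we get $\rho_1=c'(*,v)=\rho_5+1$. This contradicts \eqref{eq:agree}.
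\end{proof}

\begin{claim}\label{cl:three}
Some instance with $|\Omega|=(p+1)^2$ has the following property. If an $X$-zigzag satisfies
\begin{equation}\label{eq:generic}
S(e_1)=S(e_4)\notin\{S(e_2),S(e_3)\}\quad\text{and}\quad T(e_2)=T(e_5)\notin\{T(e_3),T(e_4)\},
\end{equation}
then $a\ne a'$ in each of its lifts.
\end{claim}

\begin{proof}
Take $\Omega=(\F_p\cup\{*\})^2$, and set
\[
\omega_{e,i}=(S(e)[i],*),\qquad\pi_{e,i}=\tau_{S(e)[i]}\times\tau_{T(e)[i]} .
\]
Suppose that a lift has $a=a'$, so that $t_1=t_2$ and $t_3=t_4$. Write $s=S(e_1)[i]$ and $v=T(e_5)[i]$. For all but fewer than $4k$ values of $i$ we have $s\notin\{S(e_2)[i],S(e_3)[i]\}$ and $v\notin\{T(e_3)[i],T(e_4)[i]\}$. For such $i$,
\[
\pi_2(s,*)=(s,v)=\pi_3(s,v),\qquad\pi_4(s,v)=(*,v)=\pi_5(\omega_5).
\]
Also $(s,*)\ne\omega_2$ and $(s,v)\notin\{\omega_3,\omega_4\}$. Therefore \eqref{eq:transport} gives
\[
\rho_1=t_2(s,*)=c(s,v)=t_3(s,v)=t_4(s,v)=c'(*,v)=\rho_5+1,
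\]
again contradicting \eqref{eq:agree}.
\end{proof}

Let $\cH'$ be the extension from Claim~\ref{cl:three}. Its new coordinates are strings of $k'=p(p+1)^2=O(k^6)$ bits. Apply Claim~\ref{cl:two} to $\cH'$ with $k'$ in place of $k$ (and a correspondingly larger prime). Here we take $I(x,a)=a$, and we pull $S$ back to $\cH'$ and pad it with zeros. The result is an extension of $\cH$ of degree $2^{O(k^{36})}$, with $50^{-2}$-dense fibres, which blocks every $X$-zigzag satisfying \eqref{eq:generic}.

Exchanging $Y$ with $Z$ and reversing the five edges preserves $X$-zigzags. So Claim~\ref{cl:one} also yields an extension which blocks the $X$-zigzags in which $T(e_2)=T(e_5)$ and exactly one of $T(e_3),T(e_4)$ equals $T(e_2)$.

Every $X$-zigzag satisfying \eqref{eq:pattern} either satisfies \eqref{eq:generic} or is covered by one of the two versions of Claim~\ref{cl:one}. The product of the three extensions is as required, since $50^{-4}>10^{-7}$.
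\end{proof}

\subsection{Zigzags with distant vertices}

In the next lemma the vertices have positions in a torus of dimension $D$. It will be essential that the logarithm of the degree is almost linear in $D$.

\begin{lemma}\label{lem:far}
Let $D$ be large and let $\cH$ be a $3$-graph with at most $2^{D^2}$ edges. Suppose that each vertex $v$ has a position $\hat v\in\T^D$, and that $\|\hat x+\hat y+\hat z\|\le D^{-20}$ for every edge $(x,y,z)$. Then $\cH$ has an extension which blocks every $X$-zigzag with $\|\hat x'-\hat x\|\ge D^{-3}$, and whose fibres are towers with two layers. The orders of the layers depend only on $D$ and are at most $2^{D\log^4D}$.
\end{lemma}

\begin{proof}
Let $R=\lceil5000D\log D\rceil$. We first choose maps which separate distant points many times.

\begin{claim}\label{cl:characters}
There are maps $\chi_r(u)=\xi_r\cdot u+\beta_r$ from $\T^D$ to $\T$, where $r\in[R]$, $\xi_r\in[D^4]^D$ and $\beta_r\in\T$, with the following property. Whenever $\|u'-u\|\ge D^{-3}$, at least $R/100$ indices $r$ satisfy $\|\chi_r(u')\|\le1/5$ and $\|\chi_r(u)\|\ge3/10$.
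\end{claim}

\begin{proof}
Choose all $\xi_r$ and $\beta_r$ independently and uniformly. Fix $u,u'$ with $\|u'-u\|\ge D^{-3}/2$, and put $g=\xi_r\cdot(u-u')$. Summing a geometric series gives $|\mathbb E\cos(2\pi g)|\le1/D$. Since $\cos(2\pi g)\ge1/2$ when $\|g\|\le1/6$, we have $\|g\|>1/6$ with probability at least $1/3-1/D$. Given such a $\xi_r$, the event
\[
\|\chi_r(u')\|\le\tfrac15-\tfrac1D\quad\text{and}\quad\|\chi_r(u)\|\ge\tfrac3{10}+\tfrac1D
\]
has probability at least $\frac16-\frac1{10}-\frac2D$ over $\beta_r$. So its overall probability is at least $1/50$. By Chernoff's bound, the probability that it holds for fewer than $R/100$ indices is at most $e^{-R/400}<D^{-12D}$.

Hence some choice works for all such pairs $u,u'$ whose coordinates are multiples of $D^{-6}$. Rounding any point to this grid changes each $\chi_r$ by at most $1/D$, and the claim follows.
\end{proof}

For a vertex $v$, write
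\[
\zeta_r(v)=\exp(2\pi\mathrm i\,\chi_r(\hat v)),\qquad\phi_r(v)=\one[\|\chi_r(\hat v)\|\le1/5],\qquad\psi_r(v)=\one[\|\chi_r(\hat v)\|\ge3/10].
\]

\emph{The first layer.}
Let $Q=R^3$ and $m=Q^R$. For $e=(x,y,z)\in\cH$ and $a\in\mathbb C^R$, let $\alpha_e(a)=[f]_Q\in\Z_m$, where
\[
f_r=\re\big(a_r\zeta_r(y)\big)+\frac{\phi_r(x)}{2R}\qquad(r\in[R]).
\]
Suppose that the real and imaginary parts of all the $a_r$ are independent and uniform in $[0,4R]$. One of the two parts of $a_r$ has a coefficient of absolute value at least $1/\sqrt2$ in $f_r$. Conditionally on the other part, $f_r$ is thus uniform on an interval of length at least $2R$. It follows that $\alpha_e(a)$ takes each value $w\in\Z_m$ with probability
\[
p_w\le\big((1+\tfrac1{2R})/Q\big)^R\le2/m .
\]

Let $W$ consist of $m$ independent samples of $a$, which are almost surely distinct. Then
\[
\mathbb E|\alpha_e(W)|\ge\sum_w(1-e^{-mp_w})\ge\tfrac12(1-e^{-2})m>0.43m .
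\]
Changing one sample changes $|\alpha_e(W)|$ by at most one. By the bounded differences inequality, $|\alpha_e(W)|<m/3$ with probability at most $e^{-m/100}$. As $m\ge2^D$ and $|\cH|\le2^{D^2}$, we can fix $W$ so that every $\alpha_e$ is injective on some set $W_e\subseteq W$ of size at least $m/3$. Then
\[
\cL_e=\{(a,b,c)\in W_e\times\Z_m\times\Z_m:\ \alpha_e(a)+b+c=0\}
\]
is a $\frac13$-dense cyclic square with parts $W,\Z_m,\Z_m$. Let $\cH'=\cH[\cL_e]$.

\medskip
\emph{The second layer.}
For $x,x'\in X$ put $\omega_r=\zeta_r(x')\overline{\zeta_r(x)}$. If $\phi_r(x')\psi_r(x)=1$, then $|1+\omega_r|\le2\cos(\pi/10)<2$. So for a suitable $L=O(\log R)$, the polynomial $G(\omega)=-\sum_{j<L}(1+\omega)^j/2^{j+1}$ satisfies
\begin{equation}\label{eq:inverse}
|(\omega_r-1)G(\omega_r)-1|=|(1+\omega_r)/2|^L\le R^{-3}\qquad\text{whenever }\phi_r(x')\psi_r(x)=1 .
\end{equation}
The coefficients of $G$ have absolute value at most $1$, because $\sum_{j\ge i}\binom ji2^{-j-1}=1$ for every $i$.

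For a vertex $(x',a')\in X\times W$ and an edge $e=((x,a),(y,b),(z,c))$ of $\cH'$, define
\[
F((x',a'),e)=\sum_{r=1}^R\phi_r(x')\psi_r(x)\Big(b^{(r)}-\re\big((a_r'-a_r\omega_r)\,\zeta_r(y)\,G(\omega_r)\big)\Big).
\]
Expanding $G$ and taking real parts writes $F$ in the form required by Lemma~\ref{lem:rank}, with $J=O(R\log R)$ and $P=O(R)$ depending only on $D$. Apply that lemma to $\cH'$. We obtain an extension of $\cH$ whose fibres are towers with two layers, each of order $2^{O(R\log^2R)}\le2^{D\log^4D}$.

It remains to check that the second layer blocks every lift to $\cH'$ of an $X$-zigzag with $\|\hat x'-\hat x\|\ge D^{-3}$. Let $\tilde e_1,\dots,\tilde e_5$ be such a lift, with new coordinates $a,a',b,b'$ at $x,x',y,y'$. Comparing $e_2$ with $e_3$ gives $\|\hat x+\hat y'-\hat x'-\hat y\|\le2D^{-20}$, and so
\begin{equation}\label{eq:rotate}
\zeta_r(y')=\omega_r\zeta_r(y)+O(D^{-15}).
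\end{equation}
Comparing $\tilde e_2$ with $\tilde e_3$ gives $b'-b=\alpha_{e_3}(a')-\alpha_{e_2}(a)$.

Fix $r$ with $\phi_r(x')\psi_r(x)=1$, and note that $\phi_r(x)=0$. By \eqref{eq:digits} and \eqref{eq:rotate},
\[
(b')^{(r)}-b^{(r)}\equiv\re\big((a'_r-a_r\omega_r)\zeta_r(y)\big)+\frac1{2R}+O(R^{-3})\pmod1 .
\]
By \eqref{eq:inverse} and \eqref{eq:rotate}, we have $(\zeta_r(y')-\zeta_r(y))G(\omega_r)=\zeta_r(y)+O(R^{-3})$. As $|a_r|,|a_r'|=O(R)$, the index $r$ therefore contributes $\frac1{2R}+O(R^{-2})$, modulo $1$, to the difference
\[
F((x',a'),\tilde e_2)-F((x',a'),\tilde e_4).
\]
By Claim~\ref{cl:characters} there are between $R/100$ and $R$ such indices, and the others contribute nothing. So the difference is at distance at least $\frac1{200}-O(1/R)>10^{-3}$ from the integers, and the lift is blocked.
\end{proof}

\section{Proof of Proposition~\ref{prop:clean} (extensions with few zigzags)}\label{sec:clean}

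We first treat a single layer. Lemma~\ref{lem:far} deals with the zigzags whose steps are long, and a Behrend colouring detects all the others.

\begin{lemma}\label{lem:cyclic}
Let $\ell$ be a large integer, let $2\ell\le D\le2^\ell$, and let $\cC$ be a cyclic square of order at most $2^{D\ell}$. Then some $\cC'\subseteq\cC$ with $|\cC'|\ge|\cC|/2$ has an extension $\cC'[\cT_e\times\cU_e]$ which blocks all non-constant zigzags, where
\begin{itemize}
\item each $\cT_e$ is a tower with six layers, each of order at most $2^{D\log^4D}$;
\item each $\cU_e$ is a $10^{-21}$-dense square of order at most $2^{\ell^{50}}$.
\end{itemize}
The type of $\cT_e$ and the order of $\cU_e$ depend only on $D$ and $\ell$.
\end{lemma}

\begin{proof}
We may assume that $\cC\subseteq\cC_m$, where $m\le2^{D\ell}$. For $u\in\Z_m$ let
\[
\hat u=\big(2^{\ell(j-1)}u/m\big)_{j\in[D]}\in\T^D .
\]
This map is additive, so $\hat x+\hat y+\hat z=0$ on every edge. We claim that
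\begin{equation}\label{eq:separated}
\|\hat h\|\ge2^{-\ell-1}\qquad\text{for all }h\ne0 .
\end{equation}
Otherwise $\|\hat h_{j+1}\|=2^\ell\|\hat h_j\|$ for all $j<D$, and then $\|\hat h_D\|\ge2^{\ell(D-1)}/m\ge2^{-\ell}$, a contradiction.

Given $\beta\in\T^D$, let $\tilde u\in[0,1)^D$ represent $\hat u+\beta$. Call $u$ \emph{central} if $\tilde u\in[D^{-3},1-D^{-3}]^D$. For random $\beta$, each $u$ fails to be central with probability at most $2D^{-2}$. So we can fix $\beta$ such that at least half of the edges $(x,y,z)$ of $\cC$ have $x-y$, $y-z$ and $z-x$ all central. Let $\cC'$ consist of these edges.

Define $N(u)=\lfloor2^{2\ell+2}|\tilde u|^2\rfloor$. This is less than $2^{4\ell}$, so we may view it as a string of $4\ell$ bits. Suppose that $u$ is central, $h\ne0$ and $\|\hat h\|<D^{-3}$. Let $v\in(-D^{-3},D^{-3})^D$ represent $\hat h$. Then $\widetilde{u\pm h}=\tilde u\pm v$, and by \eqref{eq:separated},
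\[
2^{2\ell+2}\big(|\tilde u+v|^2+|\tilde u-v|^2-2|\tilde u|^2\big)=2^{2\ell+3}|v|^2\ge2 .
\]
Hence $N(u-h)$, $N(u)$ and $N(u+h)$ are not all equal.

Colour each edge $e=(x,y,z)$ of $\cC'$ by $S(e)=N(x-y)$ and $T(e)=N(z-x)$. In a non-constant $X$-zigzag we have $x'-x=y'-y=z'-z=h$ for some $h\neq0$. Put $u=x-y$ and $w=z-x$; these are central because $e_4,e_2\in\cC'$. The colours along the zigzag are
\[
\begin{array}{c|ccccc}
&e_1&e_2&e_3&e_4&e_5\\\hline
S&N(u)&N(u-h)&N(u+h)&N(u)&N(u+2h)\\
T&N(w-2h)&N(w)&N(w-h)&N(w+h)&N(w)
\end{array}
\]
If $\|\hat h\|<D^{-3}$, then \eqref{eq:pattern} holds, so the extension from Lemma~\ref{lem:colours} with $k=4\ell$ blocks the zigzag. If $\|\hat h\|\ge D^{-3}$, then the extension from Lemma~\ref{lem:far} blocks it. That lemma applies since $|\cC'|\le2^{2D\ell}\le2^{D^2}$.

The same argument applies to $Y$-zigzags and $Z$-zigzags. Take the product of all six extensions, and note that $3(4\ell)^{40}\le\ell^{50}$.
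\end{proof}

The lemma trades one layer for six much smaller layers and a very small square. We now apply it repeatedly.

\begin{proof}[Proof of Proposition~\ref{prop:clean}]
Set $\ell=\lfloor d^{1/200}\rfloor$ and $j_0=400A-100$. For $0\le j\le j_0$ let $N_j=d^{1/4+j/400}$, so that $N_{j_0}=d^A$. For $j\ge1$ let $D_j=\lceil N_j/\ell\rceil$. When $d$ is large,
\[
2\ell\le D_j\le2^\ell,\qquad D_j\log^4D_j\le N_{j-1},\qquad\ell^{50}\le d^{1/4}.
\]

We define a sequence of \emph{stages}. Stage $i$ consists of an integer $u_i$ and a list of integers. Each entry of the list has a \emph{level} $j$ and is at most $2^{N_j}$. At stage $0$ the list is the type of the given tower, all levels are $j_0$, and $u_0=1$.

Suppose that the first entry at stage $i$ has level $j\ge1$, and consider Lemma~\ref{lem:cyclic} with parameters $D_j$ and $\ell$. To form stage $i+1$, delete the first entry and append the six layer orders given by the lemma, each with level $j-1$. Let $u_{i+1}$ be $u_i$ times the order of the squares $\cU_e$ in the lemma. The levels along each list are non-increasing and differ by at most one. So the process ends with all levels equal to $0$, after a number of stages which depends only on $r$ and $A$.

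Call a square of order $m$ \emph{clean} if it has at most $2^{\sqrt d}m^2$ zigzags. We prove the following by backward induction on $i$.
\begin{quote}
There are $\delta_i=\delta_i(r,A)>0$ and $M_i=M_i(r,A,d)$ with this property. If $\cT$ is a tower whose type is the list at stage $i$, and $\cU$ is a $10^{-21i}$-dense square of order $u_i$, then $\cT\times\cU$ has an extension of degree $M_i$ which is clean and $\delta_i$-dense.
\end{quote}

At the last stage, $\cT\times\cU$ has order $m=2^{O_{r,A}(d^{1/4})}$. It has at most $3m^3$ zigzags, so it is already clean. Its density is bounded below in terms of $r$ and $A$, and we take $M_i=1$.

At an earlier stage, write $\cT=\cC[\cT'_e]$, where $\cC$ is the first layer. Let $j$ be the level of its order. Apply Lemma~\ref{lem:cyclic} to $\cC$, with $D_j$ and $\ell$, to get $\cC'$, $\cT_e$ and $\cU_e$. For each $e\in\cC'$, the square
\[
(\cT'_e\times\cT_e)\times(\cU\times\cU_e)
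\]
is of the form considered at stage $i+1$. So it has a clean, $\delta_{i+1}$-dense extension $\cH_e$ of degree $M_{i+1}$. Let $\cH=\cC'[\cH_e]$.

Each $\cH_e$ is an extension of $\cT_e'\times\cU$. Hence $\cH$ is an extension of $\cT\times\cU=\cC[\cT'_e\times\cU]$, with empty fibres above $\cC\setminus\cC'$. Its degree $M_i$ is $M_{i+1}$ times the order of $\cT_e\times\cU_e$, and it is $\delta_i$-dense with $\delta_i=10^{-8}\delta_{i+1}/2$.

The projection from $\cH$ to $\cC'$ factors through $\cC'[\cT_e\times\cU_e]$. So every zigzag of $\cH$ projects to a constant zigzag of $\cC'$, and thus lies within the copy of a single $\cH_e$. Summing over $e\in\cC'$ shows that $\cH$ is clean. This completes the induction.

The case $i=0$ is the proposition, since $M_0$ is a product of $O_{r,A}(1)$ factors, each at most $2^{N_{j_0-1}}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} (Conjecture~\ref{conj} fails for $k=5$)}\label{sec:main}

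We begin with the base hypergraph. Throughout this section $d$ is large, and $\eps,\delta_1,\delta_2,\dots$ are positive absolute constants.

Let $q=10^9d^{21}$, and let $X,Y,Z$ be disjoint copies of $\{0,\dots,q-1\}^d\subseteq\Z^d$. Let $\cB_0$ consist of the $q^{2d}2^d$ triples $e=(x,y,z)$ such that
\[
x+y+z\equiv\nu(e)\pmod q\qquad\text{for some }\nu(e)\in\{0,1\}^d .
\]
For an $X$-zigzag in $\cB_0$, write $\nu_i=\nu(e_i)$, and consider the integer vectors $h=x'-x$, $h'=y'-y$ and $h''=z'-z$. Modulo $q$ they satisfy
\begin{equation}\label{eq:steps}
h'=h+\nu_2-\nu_3,\qquad h''=h+\nu_4-\nu_3 .
\end{equation}
Call the zigzag, and its core, \emph{short} if \eqref{eq:steps} holds in $\Z^d$ and $\ip{h}{h'+h''}\le4\eps d$. Short $Y$-zigzags and $Z$-zigzags are defined symmetrically. The next claim fixes $\eps$.

\begin{claim}\label{cl:count}
For a suitable $\eps\in(0,1)$, the short $X$-zigzags of $\cB_0$ have at most $q^{2d}11^d$ distinct cores. At most $2q^{2d}7^d$ of these have $y=y'$ or $z=z'$.
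\end{claim}

\begin{proof}
A core is determined by $x,y,h,\nu_2,\nu_3,\nu_4$. For $(\eta,s_2,s_3,s_4)\in\Z\times\{0,1\}^3$, put
\[
g(\eta,s_2,s_3,s_4)=\eta(2\eta+s_2+s_4-2s_3)\ge2|\eta|(|\eta|-1)\ge0 .
\]
For a short core, $\ip h{h'+h''}$ is the sum of $g$ over the $d$ coordinates of $(h,\nu_2,\nu_3,\nu_4)$.

The function $g$ has exactly ten zeros: the eight with $\eta=0$, together with $(1,0,1,0)$ and $(-1,1,0,1)$. Exactly six of them satisfy $\eta+s_2-s_3=0$. So for a large constant $\lambda$, the sum of $e^{-\lambda g}$ over all of $\Z\times\{0,1\}^3$ is at most $10.5$, and its sum subject to $\eta+s_2-s_3=0$ is at most $6.5$.

Choose $\eps$ with $e^{4\lambda\eps}\le11/10.5$. Then there are at most $e^{4\lambda\eps d}10.5^d\le11^d$ possibilities for $(h,\nu_2,\nu_3,\nu_4)$. At most $e^{4\lambda\eps d}6.5^d\le7^d$ of them have $h'=0$, and the case $h''=0$ is symmetric.
\end{proof}

The \emph{cell} of a vertex $v$ is $\bar v=(\lfloor v_j/1000\rfloor)_{j\in[d]}$. For $e=(x,y,z)$ write $\bar e=(\bar x,\bar y,\bar z)$, and let $\bar\cB=\{\bar e:e\in\cB_0\}$.

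For vertices $u,v$ in different parts, let $t(u,v)$ be the number of $j$ with $u_j+v_j\equiv1\pmod{1000}$. The $2^d$ vertices which complete $u,v$ to an edge of $\cB_0$ lie in exactly $2^{t(u,v)}$ cells, with $2^{d-t(u,v)}$ in each. We call these cells \emph{available} to the pair.

Let $t_0=\lfloor d/500\rfloor$. In a uniformly random edge of $\cB_0$, each of the three pairs is uniformly distributed, so its value of $t$ is binomial with mean $d/1000$. Hence almost all edges satisfy the first two conditions below. By the pigeonhole principle, there is $\cB_1\subseteq\cB_0$ with $|\cB_1|\ge\delta_1q^{2d}2^d$ such that every edge $(x,y,z)\in\cB_1$ satisfies all three.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} All coordinates of $x,y,z$ lie in $[q/d^2,\,q-q/d^2]$.
\item\label{B2} Each of $t(x,y),t(y,z),t(z,x)$ is at most $t_0$.
\item\label{B3} Modulo $10^9d$, the numbers $\ip xy,\ip yz,\ip zx$ lie, respectively, in three fixed intervals of length $\eps d$.
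\end{enumerate}

\begin{claim}\label{cl:short}
There are an absolute constant $A_0\in\mathbb N$ and an extension $\bar\cB[\cT_\kappa]$ with the following properties. The fibres $\cT_\kappa$, $\kappa\in\bar\cB$, are towers of a common type with nine layers, each of order at most $2^{d^{A_0}}$. Every zigzag of $\cB_1$ whose image in $\bar\cB$ is not blocked is short.
\end{claim}

\begin{proof}
We give three layers for $X$-zigzags. The product with their analogues for $Y$ and $Z$ is then as required.

Give the cell $\bar v$ the position $1000\bar v/q\in\T^d$. The positions in an edge of $\bar\cB$ sum to within $3000/q\le d^{-20}$ of zero, and $|\bar\cB|\le q^{3d}\le2^{d^2}$. So Lemma~\ref{lem:far} applies with $D=d$. This gives two layers.

For the third, let $\xi=\sqrt{2s}\,\xi_0$, where $s$ is exponential with mean $1$ and $\xi_0$ is an independent standard Gaussian vector in $\R^d$. Then $\mathbb E\cos\ip\xi v=\mathbb E\,e^{-s|v|^2}=1/(1+|v|^2)$. By Hoeffding's inequality and a union bound, there are $J_0=O(d^3q^4\log q)$ vectors $\xi_i$ such that $\theta(v)=\frac1{2J_0}\sum_{i=1}^{J_0}\cos\ip{\xi_i}v$ satisfies
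\begin{equation}\label{eq:theta}
\Big|\theta(v)-\frac1{2(1+|v|^2)}\Big|\le\frac1{100dq^2}\qquad\text{for all }v\in\{-q,\dots,q\}^d .
\end{equation}
Define
\[
F(\bar x',(\bar x,\bar y,\bar z))=\theta(\bar x'-\bar x)\,\ip{\bar x'-\bar x}{\bar y}.
\]
By the addition formula for the cosine, $F$ has the form required by Lemma~\ref{lem:rank} with $J,P\le d^{O(1)}$. That lemma gives an extension of $\bar\cB$ of degree $2^{d^{O(1)}}$. We take its product with the previous extension.

Now consider an $X$-zigzag of $\cB_1$ whose image is not blocked. By the choice of the first two layers, every coordinate of $h$ is within $2q/d^3$ of a multiple of $q$. By \ref{B1}, all coordinates of $h,h',h''$ have absolute value at most $q-2q/d^2$. It follows that $|h_j|\le2q/d^3$ for all $j$, and then that \eqref{eq:steps} holds in $\Z^d$.

Put $v=\bar x'-\bar x$ and $v'=\bar y'-\bar y$. Since $|h'_j-h_j|\le1$, we have $|v'_j-v_j|\le2$ for all $j$. Suppose that $|v|\ge8\sqrt d$. Then $\frac34|v|^2\le\ip v{v'}\le\frac54|v|^2$, while \eqref{eq:theta} gives $0.48\le\theta(v)|v|^2\le0.51$. Hence
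\[
F(\bar x',\bar e_2)-F(\bar x',\bar e_4)=\theta(v)\ip v{v'}\in[1/4,3/4],
\]
so the image is blocked, a contradiction.

Therefore $|v|<8\sqrt d$, and $|h|\le9000\sqrt d$. Since $h_j$ and $h'_j$ are integers differing by at most one, we get $0\le\ip h{h'}\le|h|^2+|h|\sqrt d\le10^8d$. On the other hand,
\[
\ip h{h'}=\ip{x'}{y'}-\ip x{y'}-\ip{x'}y+\ip xy,
\]
and these four pairs lie in $e_1,e_2,e_3,e_4$. By \ref{B3}, $\ip h{h'}$ is within $2\eps d$ of a multiple of $10^9d$. Thus $\ip h{h'}\le2\eps d$. The same argument with $e_2,e_3,e_4,e_5$ gives $\ip h{h''}\le2\eps d$, so the zigzag is short.
\end{proof}

Next we pass to a subgraph in which each short zigzag stays within one triple of cells, while pairs still lie in exponentially many edges on average.

\begin{claim}\label{cl:base}
There are $K$ and $n_0$ with $2^{d/250}\le K\le2^{d/100}$ and $2^d\le n_0\le q^d$, and a subgraph $\cB\subseteq\cB_1$ with parts of size $n_0$, such that
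\begin{enumerate}[label=\upshape(\roman*)]
\item\label{i} $|\cB|\ge\delta_2Kn_0^2$, and every pair lies in at most $7K$ edges of $\cB$;
\item\label{ii} if $e,f\in\cB$ share two vertices, then $\bar e=\bar f$;
\item\label{iii} every short $X$-zigzag of $\cB$ has $x=x'$ or $(y,z)=(y',z')$, and symmetrically for $Y$ and $Z$.
\end{enumerate}
\end{claim}

\begin{proof}
Set $\rho=2^{-0.99d}$, $\sigma=2^{-3t_0}$, $K=\rho\sigma2^d$ and $n_0=\lfloor2\rho q^d\rfloor$. The bounds on $K$ and $n_0$ hold. Make the following choices independently.
\begin{itemize}
\item Keep each vertex with probability $\rho$.
\item For each pair of vertices in different parts, choose one of its available cells uniformly.
\item Accept each $(x,y,z)\in\cB_1$ with probability $\sigma2^{t(x,y)+t(y,z)+t(z,x)}$, which is at most $1$ by \ref{B2}.
\end{itemize}
An edge of $\cB_1$ \emph{survives} if it is accepted, its vertices are kept, and each of its pairs chose the cell of the third vertex. This has probability $\rho^3\sigma$. So the expected number of surviving edges is at least $\delta_1K(\rho q^d)^2$. The surviving edges satisfy \ref{ii}.

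Condition on the survival of $(x,y,z)$. Another edge through $x,y$ can survive only if its third vertex lies in the cell $\bar z$. There are at most $2^{d-t(x,y)}$ such edges, and each survives with conditional probability $\rho\sigma2^{t(x,y)}$. So the expected number which survive is at most $K$. The same holds for the other two pairs. By Markov's inequality, with conditional probability at least $1/2$, each pair of $(x,y,z)$ lies in at most $6K$ other surviving edges. Delete all surviving edges for which this fails.

A core which violates \ref{iii} spans six or five vertices. In the latter case, for an $X$-zigzag, it has $y=y'$ or $z=z'$. By Claim~\ref{cl:count}, the expected number of violating cores whose vertices are all kept is at most
\[
3q^{2d}\big(\rho^611^d+2\rho^57^d\big)=3(\rho q^d)^2\big((2^{-3.96}\cdot11)^d+2(2^{-2.97}\cdot7)^d\big)=o\big((\rho q^d)^2\big).
\]
Delete an edge from each violating core that remains.

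The expected number of edges left is at least $\frac13\delta_1K(\rho q^d)^2$. By Chernoff's bound, the probability that more than $n_0$ vertices are kept in some part is $o(q^{-3d})$, so this event contributes $o(1)$ to the expectation. Hence some outcome, padded with isolated vertices, is as required.
\end{proof}

We can now assemble the construction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be large. Put $A=A_0+1$ and $d=\lceil(\log_2n)^{1/A}\rceil$. Take $\cB,K,n_0$ from Claim~\ref{cl:base} and the towers $\cT_\kappa$ from Claim~\ref{cl:short}, and let $m_0$ be the common order of these towers. Let $\delta_3$ and $M$ be given by Proposition~\ref{prop:clean} with $r=10$. Set
\[
\delta_4=\delta_2\delta_3,\qquad\gamma=\delta_4/300,\qquad\tau=\gamma/K,\qquad s=\Big\lfloor\frac n{6\tau n_0m_0M}\Big\rfloor .
\]
We have $\tau n_0\ge1$ and $\log(n_0m_0M)=o(d^A)=o(\log n)$. Hence $1\le s\le n\le2^{d^A}$.

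For $\kappa\in\bar\cB$, apply Proposition~\ref{prop:clean} to the tower $\cT_\kappa\times\cC_s$, whose last layer serves only to adjust the number of vertices. We get a $\delta_3$-dense square $\cL_\kappa$ of order $m=m_0sM$, which is an extension of $\cT_\kappa$ and has at most $2^{\sqrt d}m^2$ zigzags.

Let $\cH$ be the extension of $\cB$ whose fibre over $e$ is $\cL_{\bar e}$. Its parts have size $n_1=n_0m$, and $n/12\le\tau n_1\le n/6$. By Claim~\ref{cl:base}\ref{i}, it has at least $\delta_4Kn_1^2$ edges, and every pair lies in at most $7K$ of them.

We next count the cores of zigzags in $\cH$. Given a zigzag of $\cH$, say an $X$-zigzag, let $e_1,\dots,e_5$ be its projection to $\cB$. Taking cells and projecting each $\cL_\kappa$ to $\cT_\kappa$ defines a homomorphism from $\cH$ to $\bar\cB[\cT_\kappa]$. So $\bar e_1,\dots,\bar e_5$ is not blocked, and $e_1,\dots,e_5$ is short by Claim~\ref{cl:short}. By Claim~\ref{cl:base}\ref{iii}, either $x=x'$ or $(y,z)=(y',z')$. In the first case, any two consecutive edges share at least two vertices. In the second, every $e_i$ shares at least two vertices with $e_3$. In both cases Claim~\ref{cl:base}\ref{ii} gives $\bar e_1=\dots=\bar e_5=\kappa$ for some $\kappa$. Thus the fibre coordinates of our zigzag form a zigzag of the single square $\cL_\kappa$.

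There are at most $7Kn_0^2$ choices for $e_3$, and it determines $\kappa$. There are then at most $(7K)^2+7K$ choices for $(e_2,e_4)$, and at most $2^{\sqrt d}m^2$ choices for the zigzag of $\cL_\kappa$. So the zigzags of $\cH$ have $O(K^32^{\sqrt d}n_1^2)$ distinct cores.

Finally, keep each vertex of $\cH$ independently with probability $\tau$. In the induced subgraph,
\begin{itemize}
\item the expected number of edges is at least $\tau^3\delta_4Kn_1^2=\delta_4\gamma(\tau n_1)^2$;
\item the expected number of pairs of distinct edges sharing two vertices is at most
\[
\tau^4\cdot3n_1^2(7K)^2=147\gamma^2(\tau n_1)^2\le\tfrac12\delta_4\gamma(\tau n_1)^2;
\]
\item the expected number of cores of proper zigzags is
\[
O\big(\tau^6K^32^{\sqrt d}n_1^2\big)=O\big(2^{\sqrt d}/K\big)\cdot(\tau n_1)^2=o\big((\tau n_1)^2\big).
\]
\end{itemize}
Delete one edge from each such pair and each such core. What remains is linear and has no proper zigzag. Its expected number of edges is at least $\frac13\delta_4\gamma(n/12)^2$.

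The expected number of kept vertices is $3\tau n_1\le n/2$, so more than $n$ are kept with probability $e^{-\Omega(n)}$. Since $|\cH|\le n_1^3\le n^6$, this event contributes $o(1)$ to the expected number of edges. Hence some outcome has at most $n$ vertices and at least $cn^2$ edges, where $c=\delta_4\gamma/500$. Add isolated vertices to reach exactly $n$. By Lemma~\ref{lem:85}, the resulting $3$-graph has no $(8,5)$-configuration.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Conjecture~\ref{conj} holds for $k=3$ by \cite{RS} and fails for $k=5$ by Theorem~\ref{thm:main}. We have not decided any other value of $k$.

The most prominent remaining case is $k=4$. Deleting either end edge from a zigzag with five distinct edges leaves a $(7,4)$-configuration. Both end edges are used in Lemma~\ref{lem:rank} and in Claims~\ref{cl:two} and~\ref{cl:three}, so our argument does not exclude these configurations. For $k\ge6$ there is a different difficulty, as a $(k+3,k)$-configuration need not contain a proper zigzag; the $3\times3$ grid is an example with $k=6$. It also remains open whether there is an absolute constant $C$ such that $f^{(3)}(n;k+C,k)=o(n^2)$ for all $k$. Theorem~\ref{thm:main} shows that any such $C$ is at least $4$.

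The constant $c$ given by our proof is extremely small. In the other direction, Gishboliner and Solymosi \cite{GS} showed that a linear $3$-graph (not necessarily tripartite) with no $(8,5)$-configuration has at most $(1/12+o(1))n^2$ edges. As for $f^{(3)}(n;k+2,k)$, one can now ask whether $n^{-2}f^{(3)}(n;8,5)$ converges, and if so to what value.

\end{document}
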